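\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\e}{{\rm e}}
\newcommand{\ii}{{\rm i}}
\newcommand{\dd}{{\rm d}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\id}{{\rm id}}
\newcommand{\one}{{\bf 1}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cA}{{\cal A}}
\newcommand{\Enc}{{\rm Enc}}
\newcommand{\Dec}{{\rm Dec}}
\newcommand{\qed}{\hfill$\blacksquare$\medskip}

\begin{document}
\title{Entanglement Lifetime of Quantum Registers\\ via an Exact Markov Representation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a register of $N$ finite-level systems weakly coupled to local thermal Bose fields, in the presence of a weaker collective field and weak pair interactions. We prove that on a grid of times the Hamiltonian dynamics is \emph{equal} to the Markovian dynamics of Davies, interrupted by rare faults. The faults occur independently in space and time and have only classical memory. This holds at fixed coupling, for all $N$, for all times, and under arbitrary operations on the register at the grid times. We deduce that the lifetime of entanglement has two regimes. If the interactions are small compared with the relaxation rate, all entanglement vanishes for good at a time independent of $N$, whose leading order we determine. If nearest neighbour interactions of a large constant times the relaxation rate can be controlled, a chain of $N$ spins preserves entanglement for a time $\exp(N^a)$ and can compute fault tolerantly. This is true at every finite positive temperature and needs no fresh qubits, resets or measurements.
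\end{abstract}

\section{Introduction and outline of main results}

We study a register of $N$ finite-level systems, for instance qubits. Each site is coupled with strength $\lambda$ to a thermal Bose field of its own. The sites may also share a collective field and interact in pairs. For two qubits with local and collective fields this is the model of Merkli \cite{Me11}. He derived from the Hamiltonian an approximation of the reduced dynamics which is valid for all times, and showed that thermalization destroys entanglement in a finite time. The question behind that work is how long a quantum register can remain entangled. It concerns large $N$ at fixed $\lambda$, and it concerns registers on which gates are performed.

\medskip
The \textbf{main results} are Theorem \ref{thm1}, an exact representation of the reduced dynamics, and Theorems \ref{thm2} and \ref{thm3}, on the death and the survival of entanglement. The conditions on the coupling constants in these theorems do not depend on $N$ or on the time.

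\medskip
\textbf{Reduced dynamics.} Davies \cite{Da} proved that the dynamics of a fixed finite system converges to a semigroup $\e^{\tau\cL}$ as $\lambda\to0$ with $\tau=\lambda^2t$ fixed. The result has been extended to slowly driven systems \cite{DS} and to correlations at finitely many times \cite{Du}. Resonance theory gives error bounds which are uniform in time \cite{MSB,Me11,Me22}, and corrected generators make the error very small \cite{AN}. These theorems say that the true dynamics is Markovian up to an additive error. For a large register at fixed $\lambda$ this is not enough. The errors add up over sites and gates. They also have no sign, so they do not allow one to decide whether a many-body state is separable.

Theorem \ref{thm1} has no error term. Cut time into steps, and declare each site in each step faulty with a small probability $\varepsilon$, independently. Where there is no fault, apply the Davies channel. At the faults, apply completely positive single-site maps, whose weights depend on a classical record of earlier faults. We show that these maps and weights can be chosen so that the Hamiltonian dynamics is reproduced exactly, whatever is done to the register between the steps. In particular, the memory of the reservoirs is classical in the sense studied in \cite{GC,Ta,BBS}. Those works give definitions of classical memory and criteria for detecting its failure. We know of no earlier proof that weakly coupled thermal fields with energy exchange have this property, even for one qubit.

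\medskip
\textbf{Evolution of entanglement.} Yu and Eberly \cite{YE} observed that Markovian noise can remove entanglement in a finite time. For general semigroups see \cite{HRF}. Many-body systems under strong Markovian noise are treated in \cite{Ah,TC}. In equilibrium, Bakshi, Liu, Moitra and Tang \cite{BLMT} proved that Gibbs states are separable above a temperature independent of the size of the system; see also \cite{PZC}. For Hamiltonian reservoirs, \cite{Me11} bounds the disentanglement time of two qubits from above and below, but the bounds do not match as the coupling tends to zero.

Theorem \ref{thm2} treats every $N$. If the collective coupling and the pair interactions are small compared with the local relaxation rate, all entanglement is gone after the time $(\tau_*+o(1))/\lambda^2$ and never returns. The constant $\tau_*$ is determined by a single site and is sharp.

In the opposite direction, the threshold theorem \cite{AB} protects entanglement by error correction. Its versions for Hamiltonian noise \cite{TB,AGP,AKP,NP} assume a supply of fresh qubits, so the removal of entropy is not part of the model. Ben-Or, Gottesman and Hassidim \cite{BGH} showed that non-unital \emph{Markovian} noise can do the cooling itself; see \cite{SS} for local circuits. Alicki, Lidar and Zanardi \cite{ALZ} argued that fast gates, cold ancillas and Markovian noise may be incompatible once the noise is derived from a Hamiltonian. Alicki \cite{Al} singled out the existence of a stable quantum memory as the problem to be settled first from a Hamiltonian analysis. The difficulty is that cooling takes a time of order $\lambda^{-2}$, over which the reservoir is not a small perturbation.

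Theorem \ref{thm3} gives an actively controlled memory, and a universal computer, in a purely Hamiltonian model. The same reservoirs cause the errors and absorb the entropy. The required control strength is $O(\lambda^2)$. By Theorem \ref{thm2}, this order cannot be lowered.

\medskip
\textbf{Method.} At positive temperature the Davies channel is an interior point of the cone of completely positive maps. We expand the multi-time dynamics around a product of Davies channels. This gives a gas of polymers in space and time, with tensors as weights. We then write these tensors in terms of completely positive maps close to the Davies channel. The coefficients turn out to be partition functions of a dilute polymer gas with real weights, and such partition functions are positive. Polymer expansions in time around the Davies dynamics were used by De Roeck and Kupiainen \cite{DK}. Proving separability by an expansion in positive product operators goes back to \cite{Br}. The induction which gives positivity is Dobrushin's \cite{Do}. The cooling scheme in Theorem \ref{thm3} follows the idea of \cite{BGH}.

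\section{Main results}

\subsection{Model}

Each site $x=1,\ldots,N$ has state space ${\mathbb C}^d$, $d\geq2$, and Hamiltonian $H_x$. We put $H_{\rm S}=\sum_xH_x$. The local reservoirs ${\rm R}_x$ and the collective reservoir ${\rm R}$ are independent free massless Bose fields, with field operators $\phi_x$ and $\phi$. Initially they are in equilibrium at positive temperatures and are uncorrelated with the register. We write $\langle\cdot\rangle$ for their state. The Hamiltonian is
\begin{align}
H(t)={}&H_{\rm S}+\sum_xH_{{\rm R}_x}+H_{\rm R}\label{H0}\\
&+\lambda\sum_{x,\alpha}G_{x\alpha}\otimes\phi_x(g_{x\alpha})\label{Hloc}\\
&+\sum_{x,\alpha}G_{x\alpha}\otimes\phi(f_{x\alpha})+\sum_{x<y}v_{xy}(t)\label{Hcross}\\
&+h(t).\label{Hctrl}
\end{align}
The index $\alpha$ takes finitely many values. The $G_{x\alpha}$ are self-adjoint operators on site $x$, of norm at most one. The form factors may vanish, and they are square integrable with weight $1+|k|^{-1}$. The operator $v_{xy}=v_{yx}$ acts on the sites $x$ and $y$, and $v_{xx}=0$. The control $h$ acts on the register. Both are self-adjoint and piecewise continuous in $t$. We work throughout in the interaction picture with respect to \eqref{H0}. On the register this amounts to single-site rotations, which do not affect entanglement. The propagator is defined by its Dyson series in the Araki--Woods representation. We denote the reduced dynamical map of the register by $\Phi_t$.

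The \emph{type} of a site consists of $H_x$, the $G_{x\alpha}$, the $g_{x\alpha}$ and the temperature of ${\rm R}_x$. The types belong to a fixed finite list. The correlation functions are
$$
C^x_{\alpha\alpha'}(t)=\langle\phi_x(\e^{\ii t|k|}g_{x\alpha})\phi_x(g_{x\alpha'})\rangle,\qquad
C^{\rm R}_{x\alpha,y\alpha'}(t)=\langle\phi(\e^{\ii t|k|}f_{x\alpha})\phi(f_{y\alpha'})\rangle .
$$
We call \eqref{Hcross} the \emph{crosstalk} and measure it by
\begin{equation}
\chi=\max_x\sum_y\Big(\sum_{\alpha,\alpha'}\int_{\mathbb R}|C^{\rm R}_{x\alpha,y\alpha'}(t)|\,\dd t+\sup_t\|v_{xy}(t)\|\Big).
\end{equation}
No geometry is assumed. Our first condition is the integrability used by Davies.

\begin{itemize}
\item[(A)] The even function $c(t)=\max\sum_{\alpha,\alpha'}|C^x_{\alpha\alpha'}(t)|$, where the maximum is over the types, is integrable.
\end{itemize}

Let $G_{x\alpha}(t)=\e^{\ii tH_x}G_{x\alpha}\e^{-\ii tH_x}$ and
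\begin{equation}
{\cal R}_x(t)\rho=-\sum_{\alpha,\alpha'}\int_0^\infty\Big[G_{x\alpha}(t),\ C^x_{\alpha\alpha'}(u)\,G_{x\alpha'}(t-u)\rho-\overline{C^x_{\alpha\alpha'}(u)}\,\rho\,G_{x\alpha'}(t-u)\Big]\dd u .
\label{redfield}
\end{equation}
This is a trigonometric polynomial in $t$. Its constant term is the \emph{Davies generator} $\cL_x$, which has the Lindblad form \cite{Da}
\begin{equation}
\cL_x\rho=Q_x\rho+\rho Q_x^*+\sum_jA_{xj}\rho A_{xj}^* .
\label{lindblad}
\end{equation}
Our second condition is an irreducibility (Fermi golden rule) condition. We also consider a stronger form of it.
\begin{itemize}
\item[(F)] For each type, $\one$ and the $A_{xj}$ generate the algebra of all $d\times d$ matrices.
\item[(F$_+$)] For each type, $\one$ and the $A_{xj}$ span the space of all $d\times d$ matrices.
\end{itemize}

The main example is the \emph{spin} of \cite{Me11}. Here $H_x=BS^z$ with $B>0$, the inverse temperature is $\beta\in(0,\infty)$, and the coupling operators are the Pauli matrices $G_1=S^x$ and $G_2=S^z$. With $\widehat C(\omega)=\int\e^{\ii\omega t}C(t)\dd t$, the populations and the coherences relax under $\cL$ at the rates
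$$
\Gamma_1=\widehat C_{11}(2B)+\widehat C_{11}(-2B),\qquad\Gamma_2=\tfrac12\Gamma_1+2\widehat C_{22}(0).
$$
The Gibbs state $\sigma\propto\e^{-\beta BS^z}$ is stationary. Condition (F) means $\Gamma_1>0$. Condition (F$_+$) means that, in addition, $\widehat C_{22}(0)>0$.

\subsection{Results}

A \emph{channel} is a completely positive trace preserving map. For linear maps on matrices, $Y\leq Y'$ means that $Y'-Y$ is completely positive, and $\|Y\|$ is the diamond norm.

\subsubsection{Exact Markov representation}

Fix $T>0$ and put $\tau=\lambda^2T$. The \emph{steps} are the intervals $I_k=[(k-1)T,kT)$, $k=1,\ldots,n$. In each step the sites are partitioned into blocks of at most $b$ sites. The partition may change from step to step. A \emph{box} $\ell=(X,k)$ is a block $X$ together with its step $k$. We assume that during $I_k$ the control is a sum of terms $h_\ell(t)$ acting on the single blocks, with
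\begin{equation}
\|h_\ell(t)\|\leq K\lambda^2 .
\end{equation}
The \emph{Davies channel} $\Lambda_\ell$ of the box is the propagator over $I_k$ generated by
$$
-\ii[\widetilde h_\ell(t),\,\cdot\,]+\lambda^2\sum_{x\in X}\cL_x,\qquad\widetilde h_\ell(t)=\e^{\ii tH_{\rm S}}h_\ell(t)\e^{-\ii tH_{\rm S}}.
$$
For $b=1$ and $K=0$ it is simply $\e^{\tau\cL_x}$.

Between the steps we allow arbitrary instantaneous operations. Their effect is described by the process tensor \cite{FV,CDP,Po}. Write the full propagator over $I_k$ as $\sum_iO_i\otimes U_{k,i}$, where the $O_i$ form a basis of register operators, and set
\begin{equation}
\Upsilon=\sum_{i_1,j_1,\ldots,i_n,j_n}\big\langle U_{1,j_1}^*\cdots U_{n,j_n}^*U_{n,i_n}\cdots U_{1,i_1}\big\rangle\ \bigotimes_{k=1}^n\big(\rho\mapsto O_{i_k}\rho\,O_{j_k}^*\big).
\label{process}
\end{equation}
Suppose that the register and an ancilla start in the state $\rho$, and that maps ${\cal O}_k$ are applied to them at the times $kT$. Their exact state at time $nT$ is obtained from $\Upsilon$ by replacing each product $Y_1\otimes\cdots\otimes Y_n$ by $Y_n{\cal O}_{n-1}\cdots Y_2{\cal O}_1Y_1\rho$. Taking all ${\cal O}_k=\id$ gives $\Phi_{nT}$. We view $\Upsilon$ as an element of $\bigotimes_\ell{\mathfrak B}_\ell$, where ${\mathfrak B}_\ell$ is the space of linear maps on the matrices of the block of $\ell$. The small parameter is
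\begin{equation}
\delta=\frac1T+\int_{\mathbb R}\min\{1,|t|/T\}\,c(t)\,\dd t+\frac{\chi}{\lambda^2}.
\end{equation}
By (A), $\delta\to0$ as $T\to\infty$ and $\chi/\lambda^2\to0$.

\begin{thm}[Exact Markov representation]\label{thm1}
Assume (A) and (F), and fix $b\geq1$, $K\geq0$ and $0<\tau_-\leq\tau_+$. There is a constant $C_0$, depending only on these numbers and on the list of types, with the following property. Let $\tau\in[\tau_-,\tau_+]$, and let $\varepsilon,r\in(0,1)$ satisfy
\begin{equation}
\varepsilon r\geq C_0\sqrt\delta .
\label{small}
\end{equation}
Then, for all $N$ and $n$ and all partitions and controls as above,
\begin{equation}
\Upsilon=\sum_F\varepsilon^{|F|}(1-\varepsilon)^{|F^c|}\ \bigotimes_{\ell\notin F}\Lambda_\ell\ \otimes\ \sum_{a}\ \bigotimes_{k=1}^n{\cal I}_k(F,a).
\label{rep}
\end{equation}
Here $F$ runs over all sets of boxes, and $a=(a_\ell)_{\ell\in F}$ assigns to each $\ell\in F$ a label from a finite set $\cA_\ell$. With $F_k$ the part of $F$ in step $k$,
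$$
{\cal I}_k(F,a)=q_k(F,a)\bigotimes_{\ell\in F_k}\Lambda_{\ell,a_\ell},
$$
and the following holds.
\begin{itemize}
\item[(i)] The maps $\Lambda_{\ell,a_\ell}\in{\mathfrak B}_\ell$ satisfy $(1-r)\Lambda_\ell\leq\Lambda_{\ell,a_\ell}\leq(1+r)\Lambda_\ell$.
\item[(ii)] The number $q_k(F,a)$ is positive and depends only on the part of $(F,a)$ in the steps $1,\ldots,k$.
\item[(iii)] For every $F$ and all values of the earlier labels, the sum of ${\cal I}_k(F,a)$ over the labels of step $k$ is trace preserving. (If $F_k=\emptyset$ then $q_k=1$.)
\end{itemize}
If (F$_+$) holds, $b=1$ and $K=0$, then a single constant $C_0$ serves for all $\tau\in(0,\tau_+]$.
\end{thm}

\noindent\textbf{Discussion.} \textbf{(1)} We call the boxes in $F$ \emph{faulty}. By (i)--(iii), a quantum instrument made of product maps acts on the faulty boxes of each step. Its classical outcome is all that is passed on to later steps. The other boxes leave no record. The theorem describes everything that can be observed on the register at the grid times. It makes no claim about the state of the actual reservoirs.

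\textbf{(2)} If $\int|t|c(t)\dd t<\infty$ and $\chi=0$, then $\delta=O(1/T)$. At fixed $\tau$ and $r$ one can then take $\varepsilon=O(|\lambda|)$. Under (F$_+$) the step length $T$ need not grow as $\lambda\to0$. The memory is then classical beyond a time resolution which does not depend on the coupling.

\textbf{(3)} Under (F$_+$) we have $\e^{\tau\cL_x}\geq\e^{-\kappa\tau}\id$ for some $\kappa$, by Lemma \ref{rank}(b). For $b=1$ and $K=0$, each site in each step is therefore left untouched with probability $(1-\varepsilon)\e^{-\kappa\tau}$, independently. The Hamiltonian noise is thus an instance of the local stochastic noise model of error correction. Threshold theorems proved for that model, such as the one for low density parity check codes \cite{Go14}, apply to it.

\textbf{(4)} Positive temperature enters through (F). At zero temperature no $A_{xj}$ raises the energy, and (F) fails for the spin.

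\subsubsection{Disentanglement time}

A completely positive map is \emph{entanglement breaking} if it has the form $\rho\mapsto\sum_j\Tr(M_j\rho)\rho_j$ with $M_j,\rho_j\geq0$. Equivalently, its Choi matrix is separable \cite{HSR}. Let $\tau_*$ be the smallest $\tau$ such that $\e^{\tau\cL_x}$ is entanglement breaking for every site $x$.

\begin{thm}[Sharp disentanglement time]\label{thm2}
Assume (A) and (F), and let $h=0$. Then $0<\tau_*<\infty$. For each $\eta\in(0,\tau_*/2)$ there are $\lambda_0,\chi_0>0$, independent of $N$, such that the following holds for $0<|\lambda|\leq\lambda_0$ and $\chi\leq\chi_0\lambda^2$.

\medskip
{\bf A.} \emph{(Death.)} For all $t\geq(\tau_*+\eta)/\lambda^2$,
\begin{equation}
\Phi_t(\rho)=\sum_j\Tr\big[(M_{j1}\otimes\cdots\otimes M_{jN})\rho\big]\ \rho_{j1}\otimes\cdots\otimes\rho_{jN},
\label{classical}
\end{equation}
where the sum is finite and the $M_{jx},\rho_{jx}$ are positive single-site matrices depending on $t$. Hence, for every initial state, the $N$ sites and any external system are fully separable.

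\medskip
{\bf B.} \emph{(Survival.)} For $\eta\leq\lambda^2t\leq\tau_*-\eta$, the map $\Phi_t$ is not entanglement breaking. If the sites are identical qubits and $N\geq N_0(\eta)$, there is an initial state $\rho$ of the register such that $\Phi_t(\rho)$ is entangled for all these $t$.
\end{thm}

\noindent\textbf{Discussion.} \textbf{(1)} For the spin, the two transition probabilities of $\e^{\tau\cL}$ have product $(1-\e^{-\Gamma_1\tau})^2/(2\cosh\beta B)^2$. By the partial transposition criterion \cite{H96}, the channel is entanglement breaking exactly when this product is at least $\e^{-2\Gamma_2\tau}$. So $\tau_*$ is the solution of
$$
2\cosh(\beta B)\,\e^{-\Gamma_2\tau_*}=1-\e^{-\Gamma_1\tau_*}.
$$

\textbf{(2)} The crosstalk acts at all times, and its total strength $N\chi$ may be arbitrarily large. The map $\Phi_t$ need not be close to any product map. In contrast to the two-qubit results of \cite{Me11}, however, we need the crosstalk per site to be at most a fixed small fraction of the local rate.

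\subsubsection{Entanglement survival under control}

Now let the register be a chain of identical spins. A control is \emph{$K$-admissible} if it is a sum of nearest neighbour terms with $\|h_{x,x+1}(t)\|\leq K\lambda^2$. No instantaneous operations are performed.

\begin{thm}[Hamiltonian threshold theorem]\label{thm3}
Let $B>0$ and $0<\beta<\infty$, and assume (A) and $\Gamma_1>0$. There are positive constants $K,\tau,C,a,\lambda_0,\chi_0$ such that the following holds for $0<|\lambda|\leq\lambda_0$ and $\chi\leq\chi_0\lambda^2$, with $T=\tau/\lambda^2$.

\medskip
{\bf A.} \emph{(Computation.)} Let $\cQ$ be a unitary circuit of depth $D$ on a line of $w$ qubits, over the universal gate set of \cite{AB}. Let $0<\eta<1/2$, $L=[C\log(wD/\eta)]^C$ and $N\geq wL$. There are a $K$-admissible control and a time $t\leq DLT$ such that
\begin{equation}
\big\|\Dec^{\otimes w}\circ\Phi_t\circ\Enc^{\otimes w}-\cQ\big\|\leq2\eta .
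\label{comp}
\end{equation}
The channels $\Enc$ and $\Dec$ map between one qubit and a segment of at most $L$ spins, and depend on $\cQ$ only through $w$ and $D$. Spins outside the $w$ segments start in $\sigma$ and are discarded.

\medskip
{\bf B.} \emph{(Memory.)} For all large $N$ there are a $K$-admissible control and an encoding $\Enc$ of one qubit in the chain with the following property. For each multiple $t$ of $T$ with $t\leq\lambda^{-2}\exp(N^a)$ there is a channel $\Dec_t$ such that
$$
\|\Dec_t\circ\Phi_t\circ\Enc-\id\|\leq\exp(-N^a).
$$
The controls, encodings and decodings do not depend on the crosstalk.
\end{thm}

\noindent\textbf{Discussion.} \textbf{(1)} By B, the chain stays entangled with an external qubit up to the time $\lambda^{-2}\exp(N^a)$. On the other hand, a $K$-admissible control with small $K$ can be counted as crosstalk, and then Theorem \ref{thm2} applies. The best possible lifetime therefore passes from $O(\lambda^{-2})$ to at least $\lambda^{-2}\exp(N^a)$ when the available interaction strength is increased by a factor independent of $N$ and $\lambda$. In particular, the condition $\chi\leq\chi_0\lambda^2$ in Theorem \ref{thm2} has the right order. We do not claim that there is a single critical value.

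\textbf{(2)} The gates are fast compared with relaxation and slow compared with the Bohr frequency $2B$. This is how the objection of \cite{ALZ} is avoided. The reservoirs need not be cold, and their correlations need not decay exponentially. The constants depend on the temperature, and we have not tried to make them realistic.

\section{Proof of Theorem \ref{thm1}}

We treat both cases of the theorem together, and call the one in its last sentence the \emph{short-step case}. Constants depend only on the data allowed for $C_0$. We may assume $\delta\leq1$, and we put $\theta=\tau/\tau_+\leq1$. The Choi matrix of a map is $J(Y)=\sum_{i,j}Y(|i\rangle\langle j|)\otimes|i\rangle\langle j|$. With $|A\rangle=\sum_iA|i\rangle\otimes|i\rangle$, the map $\rho\mapsto A\rho A'^*$ has Choi matrix $|A\rangle\langle A'|$. We write $J_\ell=J(\Lambda_\ell)$.

\subsection{Coordinates around the Davies channel}

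\begin{lem}\label{rank}
(a) Under (F) there is $c_1>0$ such that $J_\ell\geq c_1\one$ for all boxes, all controls and all $\tau\in[\tau_-,\tau_+]$.

(b) Under (F$_+$) there is $\kappa>0$ such that $J(\cL_x+\kappa\,\id)$ is positive definite and
$$
\e^{\tau\cL_x}\geq\e^{-\kappa\tau}\big(\id+\tau(\cL_x+\kappa\,\id)\big),\qquad\tau\geq0 .
$$
\end{lem}

\noindent\textbf{Proof.} (a) Rescale time by $\lambda^2$. Then $\Lambda_\ell$ is the propagator over $[0,\tau]$ of $-\ii[u(s),\cdot\,]+\sum_{x\in X}\cL_x$, where $u$ is self-adjoint and $\|u(s)\|\leq K$. Consider any measurable $u$ of this kind on $[0,\tau_+]$. Let $W(s,s')$ be the matrix propagator of $-\ii u(s)+\sum_{x\in X}Q_x$. It is continuous and invertible. Expanding in the last term of \eqref{lindblad} expresses $J_\ell$ as a sum of integrals of the positive matrices $|A\rangle\langle A|$, with
$$
A=W(\tau,s_p)A_{x_pj_p}W(s_p,s_{p-1})\cdots A_{x_1j_1}W(s_1,0),\qquad p\geq0 .
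$$
By continuity, a null vector of $J_\ell$ is orthogonal to $|A\rangle$ for all $0\leq s_1\leq\dots\leq s_p\leq\tau$. By (F), the matrices $A$ with all $s_i=0$ already span the matrix algebra of the block. Hence $J_\ell$ is positive definite.

The pairs $(\tau,u)$ form a compact metrizable set when $u$ carries the weak$^*$ topology of $L^\infty$. The channel depends continuously on $(\tau,u)$. Indeed, the propagators are uniformly Lipschitz in time, and along a weak$^*$ convergent sequence every uniform limit solves the integral equation of the limiting control. There are only finitely many combinations of types in a block, so (a) follows.

(b) On the orthogonal complement of $|\one\rangle$, the quadratic form of $J(\cL_x)$ is that of $\sum_j|A_{xj}\rangle\langle A_{xj}|$. It is positive definite there by (F$_+$). Adding $\kappa|\one\rangle\langle\one|$ with large $\kappa$ gives a positive definite matrix. All terms of the exponential series of $\tau(\cL_x+\kappa\,\id)$ are then completely positive, and we keep the first two. \qed

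For $\ell=(X,k)$ let $P_1,\ldots,P_{M_\ell}$, $M_\ell=d^{4|X|}$, be a Hilbert--Schmidt orthonormal basis of self-adjoint matrices of the size of $J_\ell$. Define $E_i\in{\mathfrak B}_\ell$ and linear functionals $\xi_i$ by
$$
J(E_i)=J_\ell^{1/2}P_iJ_\ell^{1/2},\qquad\xi_i(Y)=\Tr\big(P_iJ_\ell^{-1/2}J(Y)J_\ell^{-1/2}\big).
$$
Then
\begin{equation}
Y=\sum_i\xi_i(Y)E_i,\qquad-\Lambda_\ell\leq E_i\leq\Lambda_\ell .
\label{basis}
\end{equation}
For an element $w$ of a tensor product of spaces ${\mathfrak B}_\ell$, let $|w|$ be the sum of the absolute values of its coordinates in the product basis. This norm is multiplicative on tensor products. We call $w$ \emph{real} if its coordinates are real. This is the case exactly when $w$ is fixed by the antilinear map which sends $Y$ to $\rho\mapsto Y(\rho^*)^*$ in every factor.

An \emph{insertion} is a left or right multiplication by a self-adjoint single-site matrix of norm at most one. The \emph{control propagator} $V_\ell(t,s)$ is the unitary channel generated by $-\ii[\widetilde h_\ell,\cdot\,]$. There is $C_1\geq1$ such that
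\begin{align}
|Y|&\leq C_1\theta^{-1}\|Y\|&&\mbox{for all $Y\in{\mathfrak B}_\ell$},\label{cost1}\\
|Y|&\leq C_1\theta^{-j/2}&&\mbox{if $Y$ is a product of $j\geq0$ insertions and of control propagators.}\label{cost2}
\end{align}
For $\tau\in[\tau_-,\tau_+]$ this is immediate from Lemma \ref{rank}(a). In the short-step case, part (b) gives $J_\ell\geq c_1(|\one\rangle\langle\one|+\theta\one)$ for some $c_1>0$. This proves \eqref{cost1}, and hence \eqref{cost2} for $j\geq2$. It also gives $\|J_\ell^{-1/2}|\one\rangle\|\leq C$ and $\|J_\ell^{-1/2}|A\rangle\|\leq C\theta^{-1/2}\|A\|$. Since there is no control, $J(Y)$ is $|\one\rangle\langle\one|$ for $j=0$, and is $|A\rangle\langle\one|$ or $|\one\rangle\langle A|$ for $j=1$. So \eqref{cost2} holds for these $j$ too.

\subsection{Expansion in lines}

Let superscripts ${\rm l}$ and ${\rm r}$ denote left and right multiplication. For $i=(x,\alpha)$ and $j=(y,\alpha')$ put ${\sf C}_{ij}=\lambda^2\one_{x=y}C^x_{\alpha\alpha'}+C^{\rm R}_{ij}$. Let $\widetilde v_{xy}$ be $v_{xy}$ in the interaction picture. By Wick's theorem, the Dyson series of \eqref{process} is the time-ordered exponential \cite{FV} of
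\begin{multline}
-\sum_{i,j}\iint_{0\leq s<t<nT}\big(G_i^{\rm l}(t)-G_i^{\rm r}(t)\big)\Big({\sf C}_{ij}(t-s)G_j^{\rm l}(s)-\overline{{\sf C}_{ij}(t-s)}\,G_j^{\rm r}(s)\Big)\dd s\,\dd t\\
-\ii\sum_{x<y}\int_0^{nT}\big(\widetilde v_{xy}^{\,\rm l}(t)-\widetilde v_{xy}^{\,\rm r}(t)\big)\dd t ,
\label{exponent}
\end{multline}
with control propagators placed between consecutive factors.

To spell this out, expand $\widetilde v_{xy}(t)$ in products of elements of an orthonormal basis of self-adjoint single-site matrices. The coefficients are real, and their absolute values sum to at most $C\|v_{xy}(t)\|$. Then \eqref{exponent} is an integral over pairs of insertions, each with a site and a time, with respect to a finite complex measure $\nu$. We call such a pair a \emph{line} and its two insertions its \emph{ends}. The formula reads
\begin{equation}
\Upsilon=\sum_{p\geq0}\frac1{p!}\int\nu(\dd e_1)\cdots\nu(\dd e_p)\ \bigotimes_\ell Y_\ell(e_1,\ldots,e_p).
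\label{lines}
\end{equation}
Here $Y_\ell$ is the control propagator of the box $\ell$, with the ends lying in $\ell$ inserted at their times. In particular $\|Y_\ell\|\leq1$. The Dyson series converge because a product of $p$ field operators applied to the reservoir vector has norm at most $C^p\sqrt{p!}$, with $C$ here depending on $N$. The series \eqref{lines} converges absolutely because $\nu$ is finite.

The \emph{mass} of a set of lines is its $|\nu|$-measure. Let $\mu_{\ell\ell'}$ be the mass of the lines with one end in $\ell$ and the other in $\ell'$. Crosstalk lines with an end in $\ell$ have mass at most $C\chi T\leq C\tau\delta$. A line coming from \eqref{Hloc} has both ends on the same site, so it leaves a box only by crossing the boundary of the step. For given $u$, the set of $t\in I_k$ with $t-u\notin I_k$ has length $\min\{|u|,T\}$. Therefore
\begin{equation}
\mu_{\ell\ell}\leq C\theta,\qquad\sum_{\ell'\neq\ell}\mu_{\ell\ell'}\leq C\theta\delta .
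\label{mass}
\end{equation}
Let $\Lambda^{\rm ex}_\ell\in{\mathfrak B}_\ell$ be the series \eqref{lines} for the single box $\ell$, formed with the lines which have both ends in $\ell$. The next lemma is a quantitative form of Davies' theorem.

\begin{lem}\label{onebox}
We have $\|\Lambda_\ell^{\rm ex}-\Lambda_\ell\|\leq C\theta\delta$.
\end{lem}

\noindent\textbf{Proof.} In all series below the total mass of lines is bounded by a constant. So if we remove or add the terms which contain a line from a set of mass $\mu$, or a pair of lines from a set of product mass $\mu$, the sum changes by at most $C\mu$.

First remove the crosstalk lines, at cost $C\tau\delta$. Each remaining line has times $s<t$ in the step $I=[t_0,t_1)$. Next remove the terms in which two intervals $[s,t]$ overlap. In an overlapping pair, the later end of one line lies in the interval of the other. So these pairs have mass at most
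\begin{equation}
C\lambda^4\iint_{t_0\leq s<t<t_1}(t-s)\,c(t-s)\,\dd s\,\dd t\leq C\tau^2\delta .
\label{overlap}
\end{equation}
Each line now contributes a factor $Y'V_\ell(t,s)Y''$, where $Y'$ and $Y''$ are its ends. Replace this factor by $Y'Y''V_\ell(t,s)$. The difference has norm at most $4K\lambda^2(t-s)$, so the total cost is again bounded by \eqref{overlap}. Both ends of a line now act at its later time. With this rule, put the overlapping terms back, and add the lines with $t\in I$ and $-\infty<s<t_0$. The latter have mass at most $C\tau\delta$. By \eqref{redfield}, the result is the Dyson series of the propagator $P'(t_1,t_0)$ generated by $-\ii[\widetilde h_\ell,\cdot\,]+\lambda^2\sum_{x\in X}{\cal R}_x(t)$.

Let $P$ be the propagator with $\cL_x$ in place of ${\cal R}_x(t)$, so that $P(t_1,t_0)=\Lambda_\ell$. The function ${\cal S}(t)=\sum_{x\in X}\int_{t_0}^t({\cal R}_x(s)-\cL_x)\dd s$ is uniformly bounded, since its integrand is a trigonometric polynomial without constant term. We have
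$$
P'(t_1,t_0)-P(t_1,t_0)=\lambda^2\int_{t_0}^{t_1}P(t_1,t)\,\dot{\cal S}(t)\,P'(t,t_0)\,\dd t .
$$
The propagators are bounded and their derivatives are $O(\lambda^2)$. Integration by parts bounds the right side by $C\lambda^2(1+\tau)\leq C\tau/T$. Since $\tau=\tau_+\theta\leq\tau_+$, every error above is at most $C\theta\delta$. \qed

\subsection{Polymers}

A \emph{polymer} $\gamma$ is a connected simple graph whose vertex set $V(\gamma)$ consists of boxes. A single vertex is a polymer. A family of polymers is \emph{compatible} if their vertex sets are disjoint. The empty family is compatible.

\begin{lem}\label{polymers}
There are real tensors $w(\gamma)\in\bigotimes_{\ell\in V(\gamma)}{\mathfrak B}_\ell$ such that
\begin{equation}
\Upsilon=\sum_{{\cal P}\ {\rm compatible}}\ \bigotimes_{\gamma\in{\cal P}}w(\gamma)\ \otimes\bigotimes_{\ell\notin\bigcup_{\gamma\in{\cal P}}V(\gamma)}\Lambda_\ell .
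\label{gas}
\end{equation}
They have the following properties.

(a) If all factors of $w(\gamma)$ in the last step met by $\gamma$ are composed with the trace, the result is zero.

(b) There is $C_3\geq1$ such that for every box $\ell$ and every $z\geq1$ with $C_3z^2\delta\leq1$,
$$
\sum_{\gamma:\ \ell\in V(\gamma)}z^{|V(\gamma)|}\,|w(\gamma)|\leq1 .
$$
\end{lem}

\noindent\textbf{Proof.} Each term of \eqref{lines} defines a graph on the set of all boxes, in which two distinct boxes are adjacent if some line joins them. Since $Y_\ell$ depends only on the lines with an end in $\ell$, the sum of the terms with a given graph factorizes over its connected components. A component $\gamma$ with at least one edge gives a factor which we call $w(\gamma)$. An isolated vertex $\ell$ gives $\Lambda_\ell^{\rm ex}$. We set $w(\{\ell\})=\Lambda^{\rm ex}_\ell-\Lambda_\ell$ and multiply out. This proves \eqref{gas}.

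The antilinear map defining reality exchanges left and right insertions and conjugates the coefficients. It preserves \eqref{exponent}, the graph of each term, the control propagators and the $\Lambda_\ell$. So the weights are real.

(a) Let $\gamma$ have an edge. In every term of $w(\gamma)$ each vertex carries an end, so the latest end lies in the last step. Outside a null set it belongs to a unique line. If this is a reservoir line, switch its later end between left and right. If it comes from some $v_{xy}$, switch both of its simultaneous ends. By \eqref{exponent} this reverses the sign of the coefficient and leaves the graph unchanged. In the boxes concerned only trace preserving maps act afterwards. By cyclicity, the two terms cancel when composed with the trace. The same cancellation shows that $\Lambda_\ell^{\rm ex}$ is trace preserving, which gives (a) for a single vertex.

(b) A line has two ends, so it costs a factor $\theta^{-1}$ in \eqref{cost2}. For a polymer with at least one edge we obtain
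$$
|w(\gamma)|\leq\prod_{\ell\in V(\gamma)}C_1\e^{\mu_{\ell\ell}/\theta}\prod_{\{\ell,\ell'\}\ {\rm edge\ of}\ \gamma}u_{\ell\ell'},\qquad u_{\ell\ell'}=\e^{\mu_{\ell\ell'}/\theta}-1 .
$$
By \eqref{mass}, \eqref{cost1} and Lemma \ref{onebox}, there is $C_2\geq1$ with
$$
C_1\e^{\mu_{\ell\ell}/\theta}\leq C_2,\qquad\sum_{\ell'\neq\ell}u_{\ell\ell'}\leq C_2\delta,\qquad|w(\{\ell\})|\leq C_2\delta .
$$
A connected graph with $p$ edges which contains $\ell$ has at most $p+1$ vertices. It is the image of a rooted plane tree with $p$ edges under a map which sends the root to $\ell$ and is bijective on edges. (Take a spanning tree and attach a new leaf for each remaining edge.) There are at most $4^p$ such trees. Summing over the images of the vertices, starting from the leaves, we bound the sum in (b) by
$$
C_2z\delta+\sum_{p\geq1}(C_2z)^{p+1}(4C_2\delta)^p .
$$
Put $C_3=9C_2^3$. If $C_3z^2\delta\leq1$, the ratio of the geometric series is at most $1/2$, and the whole expression is at most $C_3z^2\delta$. \qed

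\subsection{Proof of Theorem \ref{thm1}}

Let $\cA_\ell=\{1,\ldots,M_\ell\}\times\{-1,1\}$. For $(i,s)\in\cA_\ell$ define a map and a linear functional by
$$
\Lambda_{\ell,(i,s)}=\Lambda_\ell+srE_i,\qquad\zeta_{\ell,(i,s)}=\frac{sM_\ell}{\varepsilon r}\,\xi_i .
$$
Property (i) follows from \eqref{basis}. If ${\mathbb E}_\ell$ denotes the uniform average over $a_\ell\in\cA_\ell$, then
\begin{equation}
{\mathbb E}_\ell\,\Lambda_{\ell,a_\ell}=\Lambda_\ell,\qquad\varepsilon\,{\mathbb E}_\ell\big[\zeta_{\ell,a_\ell}(Y)\Lambda_{\ell,a_\ell}\big]=Y\quad(Y\in{\mathfrak B}_\ell).
\label{frame}
\end{equation}
Given a set $F$ with labels $a$, define for $V(\gamma)\subset F$ and $S\subset F$
$$
\zeta_a(\gamma)=\Big(\bigotimes_{\ell\in V(\gamma)}\zeta_{\ell,a_\ell}\Big)w(\gamma),\qquad Z_a(S)=\sum_{\cal P}\prod_{\gamma\in{\cal P}}\zeta_a(\gamma),
$$
where ${\cal P}$ runs over the compatible families of polymers with vertices in $S$. These numbers are real.

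Let ${\mathbb E}$ be the expectation under which each box belongs to $F$ with probability $\varepsilon$ and carries a uniform label, all independently. We claim that
\begin{equation}
\Upsilon={\mathbb E}\Big[Z_a(F)\bigotimes_{\ell\notin F}\Lambda_\ell\otimes\bigotimes_{\ell\in F}\Lambda_{\ell,a_\ell}\Big].
\label{expect}
\end{equation}
Indeed, fix a compatible family ${\cal P}$. It occurs in $Z_a(F)$ exactly when all its vertices are faulty. By the second identity in \eqref{frame}, the expectation over the boxes of $\gamma\in{\cal P}$ gives $w(\gamma)$. By the first, every other box gives $\Lambda_\ell$. Thus \eqref{expect} is the same as \eqref{gas}.

\medskip
\emph{Positivity.} Put $z=2d^{4b}/(\varepsilon r)$ and $C_0=2d^{4b}\sqrt{C_3}$. Then \eqref{small} says that $C_3z^2\delta\leq1$. Since $|\zeta_a(\gamma)|\leq(z/2)^{|V(\gamma)|}|w(\gamma)|$, Lemma \ref{polymers}(b) gives
\begin{equation}
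\sum_{\gamma:\ \ell\in V(\gamma)\subset F}2^{|V(\gamma)|}\,|\zeta_a(\gamma)|\leq1 .
\label{dilute}
\end{equation}
We have $Z_a(\emptyset)=1$. We show by induction on $|S|$ that $Z_a(S)\geq\frac12Z_a(S\setminus\{\ell\})>0$ for every $\ell\in S$. Separating the families which cover $\ell$ from the others gives
$$
Z_a(S)=Z_a(S\setminus\{\ell\})+\sum_{\gamma:\ \ell\in V(\gamma)\subset S}\zeta_a(\gamma)\,Z_a(S\setminus V(\gamma)).
$$
By the induction hypothesis, $0<Z_a(S\setminus V(\gamma))\leq2^{|V(\gamma)|-1}Z_a(S\setminus\{\ell\})$. By \eqref{dilute}, the sum is at most $\frac12Z_a(S\setminus\{\ell\})$ in absolute value. This completes the induction.

Write $F_{\leq k}=F_1\cup\dots\cup F_k$ and define
$$
q_k(F,a)=\frac{Z_a(F_{\leq k})}{Z_a(F_{\leq k-1})}\prod_{\ell\in F_k}\frac1{|\cA_\ell|}.
$$
Then (ii) holds. The product of the ratios is $Z_a(F)$, so \eqref{expect} becomes \eqref{rep}.

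\medskip
\emph{Trace preservation.} Fix $F$ and the labels before step $k$. Average
$$
Z_a(F_{\leq k})\bigotimes_{\ell\in F_k}\Lambda_{\ell,a_\ell}
$$
over the labels of step $k$ and compose with the trace. Consider a family in $Z_a(F_{\leq k})$ which contains a polymer $\gamma$ meeting step $k$. This is then the last step of $\gamma$. By \eqref{frame}, the average turns the contribution of $\gamma$ into a multiple of $w(\gamma)$, with the functionals $\zeta_{\ell,a_\ell}$ applied to its earlier factors. The trace annihilates this by Lemma \ref{polymers}(a). The remaining families lie in $F_{\leq k-1}$, and together they give $Z_a(F_{\leq k-1})\,\Tr$. Dividing by $Z_a(F_{\leq k-1})$ proves (iii). \qed

\section{Proof of Theorem \ref{thm2}}

The entanglement breaking maps form a closed convex cone, which is stable under composition with completely positive maps. The map $\Delta(\rho)=\Tr(\rho)\one$ has Choi matrix $\one$, so it is an interior point of this cone among the maps which preserve self-adjointness \cite{ZHSL}. By Lemma \ref{rank}(a), for each $s>0$ there is $c_s>0$ with
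\begin{equation}
\e^{s\cL_x}\geq c_s\Delta .
\label{doeblin}
\end{equation}
Hence $\e^{s\cL_x}$ is a strict contraction in trace norm on traceless self-adjoint matrices. It follows that $\e^{\tau\cL_x}\to\Tr(\cdot)\sigma_x$ as $\tau\to\infty$, where $\sigma_x\geq c_s\one$. The limit is an interior point of the cone, so $\tau_*<\infty$. The identity is not in the cone, so $\tau_*>0$.

We use Theorem \ref{thm1} with $b=1$, $K=0$, $\tau_-=\eta$ and $\tau_+=3\tau_*$. Since $T\geq\eta/\lambda^2$, condition \eqref{small} holds for any given $\varepsilon$ and $r$ once $\lambda_0$ and $\chi_0$ are small.

\medskip
\textbf{A.} For $\tau>\tau_*$, \eqref{doeblin} shows that
$$
\e^{\tau\cL_x}-c_{\tau-\tau_*}\Delta=\big(\e^{(\tau-\tau_*)\cL_x}-c_{\tau-\tau_*}\Delta\big)\,\e^{\tau_*\cL_x}
$$
is entanglement breaking. So the maps $\e^{\tau\cL_x}$ with $\tau\in[\tau_*+\eta,2(\tau_*+\eta)]$ form a compact subset of the interior of the cone. Choose $r$ so small that, for these $\tau$, every map between $(1-r)\e^{\tau\cL_x}$ and $(1+r)\e^{\tau\cL_x}$ is entanglement breaking. Take $\varepsilon=1/2$.

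Every $t\geq(\tau_*+\eta)/\lambda^2$ can be written as $nT$ with $\lambda^2T$ in this range. By \eqref{rep}, $\Phi_t$ is a finite sum, with positive coefficients, of tensor products of single-site maps. Each single-site map is a composition of $n$ entanglement breaking maps. This proves \eqref{classical}.

\medskip
\textbf{B.} Take $n=1$, $r=1/2$ and $\tau=\lambda^2t\in[\eta,\tau_*-\eta]$. Let $S$ be a set of sites and let $\rho_S$ be a state of $S$, possibly together with an external system. Put the other sites in any fixed state. With probability $(1-\varepsilon)^{|S|}$ no site of $S$ is faulty. By (iii), the state obtained at time $t$ by tracing out the other sites is therefore within $2|S|\varepsilon$, in trace norm, of
\begin{equation}
\Big(\bigotimes_{x\in S}\e^{\tau\cL_x}\Big)\rho_S .
\label{marginal}
\end{equation}
If \eqref{marginal} is entangled for $\tau=\tau_*-\eta$, it is so for all smaller $\tau$. By compactness these states keep a positive distance from the separable ones, and we can choose $\varepsilon$ accordingly. It remains to find $S$ and $\rho_S$.

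By the definition of $\tau_*$, there is a site $x$ for which $\Lambda=\e^{(\tau_*-\eta)\cL_x}$ is not entanglement breaking. For the first assertion take $S=\{x\}$, maximally entangled with an external system.

For the second we use distillation, as in \cite{MRW}. Every entangled state of two qubits is distillable \cite{H97}. Apply this to $J(\Lambda)/2$ and select the best branch of the protocol. We obtain $m$ and operators $A,A':({\mathbb C}^2)^{\otimes m}\to{\mathbb C}^2$ such that $(A\otimes A')J(\Lambda^{\otimes m})(A\otimes A')^*$ is as close to $J(\id)$ as we wish. With $W$ the transpose of $A'$, this is the Choi matrix of
$$
\Psi(\rho)=A\,\Lambda^{\otimes m}(W\rho W^*)\,A^* .
$$
Let $\psi$ be a Bell vector. If $\Psi$ is close enough to the identity, $(\Psi\otimes\Psi)|\psi\rangle\langle\psi|$ is entangled. Let $\rho_S$ be the pure state of $2m$ qubits given by the vector $(W\otimes W)\psi$. Then $\Lambda^{\otimes2m}\rho_S$ is entangled, because conjugation by $A\otimes A$ preserves separability. So we can take $N_0=2m$. \qed

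\section{Proof of Theorem \ref{thm3}}

A \emph{line circuit} acts on a row of qubits in rounds. In each round the row is partitioned into \emph{locations}. Each location is a single qubit or a pair of neighbours, and a channel is applied to it. We use the threshold theorem for independent faults in one dimension, due to Aharonov and Ben-Or; see also \cite{Go00}. Their sparse fault paths are harmless in the sense below.

\begin{thm}[\cite{AB}]\label{ABthm}
There are $p_0>0$ and $C'$ with the following property. Let $\cQ$, $w$, $D$ and $\eta$ be as in Theorem \ref{thm3}, and let $L'=[C'\log(wD/\eta)]^{C'}$. There are channels $\Enc'$ and $\Dec'$ between one qubit and a segment of at most $L'$ qubits, depending only on $w,D,\eta$, and a line circuit $\cQ'$ of unitary gates and resets on $w$ such segments, of depth between $D$ and $DL'$, such that the following holds. Call a set of locations \emph{harmless} if $\Dec'^{\otimes w}\circ\cQ'\circ\Enc'^{\otimes w}=\cQ$ holds whenever the operations at these locations are replaced by arbitrary channels. A random set which contains each location independently, with probability at most $p_0$, is harmless with probability at least $1-\eta$.
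\end{thm}

Subsets of harmless sets are harmless. We also need a remark. Suppose that the operations on a harmless set are replaced by completely positive maps. Each of these is bounded by a multiple of the completely depolarizing channel. So the decoded map lies between zero and a multiple of $\cQ$. As $J(\cQ)$ has rank one, the decoded map is a multiple of $\cQ$. By multilinearity, the same holds for replacements by arbitrary linear maps.

\begin{prop}\label{sim}
Under the assumptions of Theorem \ref{thm3}, for each $p\in(0,1)$ there are an integer $m_0$ and constants $K,\tau,\lambda_0,\chi_0>0$ with the following property. Let $0<|\lambda|\leq\lambda_0$, $\chi\leq\chi_0\lambda^2$ and $T=\tau/\lambda^2$. Let $\cQ'$ be a line circuit with $n$ rounds on $w'\leq N/m_0$ qubits. Divide the first $m_0w'$ spins into cells of $m_0$ consecutive spins, and call the first spin of each cell its data spin. Let all other spins start in $\sigma$ and be discarded at the end.

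Then there is a $K$-admissible control, determined during $I_k$ by $k$ and round $k$, for which the channel on the data spins at time $nT$ is the expectation of a random channel. This random channel is a linear combination of circuits obtained from $\cQ'$ by replacing the operations on a random set $U$ of locations by linear maps. The set $U$ is contained in a random set to which the locations belong independently, each with probability at most $p$.
\end{prop}

\noindent\textbf{Proof.} \emph{Step 1: gates from thermal spins.} Choose $p_1>0$ with $p_1+2\sqrt{p_1}\leq p/2$. Let $\cG$ be a channel on one or two qubits and put $\cG'=(1-p_1)\cG+p_1{\cal D}$, where ${\cal D}$ is completely depolarizing. Since $J({\cal D})\geq\frac14\one$, there is $\eta_1>0$, independent of $\cG$, such that every channel ${\cal N}$ with $\|{\cal N}-\cG'\|\leq\eta_1$ satisfies ${\cal N}\geq(1-p_1)\cG$.

By Stinespring's theorem, $\cG'$ can be realized by a unitary using four ancillas in the state $|0000\rangle$. We obtain them by compression \cite{SV}. The entropy of $\sigma$ is less than one bit. By the law of large numbers, the sum of the $2^{m-4}$ largest eigenvalues of $\sigma^{\otimes m}$ tends to one as $m\to\infty$. A unitary maps the corresponding eigenvectors into $|0000\rangle\otimes({\mathbb C}^2)^{\otimes(m-4)}$. We can thus fix $m$ such that for each $\cG$ there is a unitary $U_\cG$, acting on the data and on a \emph{packet} of $m$ spins, for which
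$$
\rho\mapsto\Tr_{\rm packet}\,U_\cG(\rho\otimes\sigma^{\otimes m})U_\cG^*
$$
is within $\eta_1/2$ of $\cG'$. Let ${\cal N}_\cG$ be this channel followed by $\e^{\tau\cL}$ on each data spin. We fix $\tau>0$ with $2\tau\|\cL\|\leq\eta_1/2$. Then
\begin{equation}
{\cal N}_\cG\geq(1-p_1)\,\cG .
\label{gate}
\end{equation}
The channel $\Pi=\Tr(\cdot)\sigma^{\otimes m}$ has a positive definite Choi matrix, and $(\e^{s\cL})^{\otimes m}\to\Pi$ as $s\to\infty$. So we can fix an integer $R\geq1$ with
\begin{equation}
(\e^{R\tau\cL})^{\otimes m}\geq(1-p_1)\,\Pi .
\label{reset}
\end{equation}
A cell consists of a data spin and $R$ packets, so $m_0=1+Rm$. Finally we fix $\varepsilon>0$ with $2R(2\varepsilon)^{1/(4R)}\leq p/2$.

\medskip
\emph{Step 2: the control.} In step $k$, the cells of each location of round $k$ form a block, so $b=2m_0$. Spins outside the cells are single blocks without control. Let $\ell$ be the box of a location with channel $\cG$. We want to apply $U_\cG$ to its data spins and to packet number $k$ mod $R$ of its leftmost cell.

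Up to a phase, a unitary on at most $b$ consecutive spins is a product of at most $g$ gates on neighbouring pairs, where $g$ depends only on $b$ \cite{Ba}. Each gate has a generator of norm at most $\pi$. Let $0<\tau'<\tau$. We run these gates one after another, in the interaction picture, during an initial part of the step of length $\tau'/\lambda^2$. Then we switch the control off. This control is $K$-admissible and satisfies $\|h_\ell\|\leq K\lambda^2$, with $K=\pi g/\tau'$.

Let $\Lambda^0_\ell$ be conjugation by $U_\cG$, followed by $\e^{\tau\cL}$ on every spin of the block. Duhamel's formula gives $\|\Lambda_\ell-\Lambda_\ell^0\|\leq2b\tau'\|\cL\|$. The matrix $J(\Lambda_\ell^0)$ is unitarily equivalent to a tensor power of $J(\e^{\tau\cL})$, so it has a positive lower bound independent of $\cG$. We fix $\tau'$, and with it $K$, such that
\begin{equation}
\Lambda_\ell\geq(1-\varepsilon)\Lambda_\ell^0 .
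\label{perfect}
\end{equation}
Last, we choose $\lambda_0$ and $\chi_0$ such that Theorem \ref{thm1} applies with these $b,K,\tau,\varepsilon$ and with $r=1/2$.

\medskip
\emph{Step 3: the random channel.} An inequality ${\cal N}\geq(1-q){\cal N}'$ between channels means that ${\cal N}$ is a mixture of ${\cal N}'$, with weight $1-q$, and of another channel. We describe this by a coin which succeeds with probability $1-q$. All coins are tossed in advance, independently of each other and of the set $F$ in \eqref{rep}.

Call the box of a location \emph{perfect} if it is not in $F$ and its coin for \eqref{perfect} succeeds. Boxes are imperfect independently, with probability at most $2\varepsilon$. In a perfect box $\Lambda_\ell^0$ acts.

Let $y$ be a cell and $1\leq k\leq n+R$. Call $(y,k)$ \emph{fresh} if
\begin{itemize}
\item[--] the boxes containing $y$ in those steps $k-R,\ldots,k-1$ which lie in $\{1,\ldots,n\}$ are perfect, and
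\item[--] in case $R<k\leq n$, a coin for \eqref{reset} attached to $(y,k)$ succeeds.
\end{itemize}
Under the first condition, packet $k$ mod $R$ of $y$ relaxes in isolation during these steps, after its possible use at the beginning of step $k-R$. For $R<k\leq n$ it undergoes the channel on the left of \eqref{reset}, which becomes $\Pi$ if the coin succeeds. For $k\leq R$ it stays in its initial state $\sigma^{\otimes m}$. For $k>n$ it is discarded without further interaction.

Consider a location of round $k$ with leftmost cell $y$ and channel $\cG$, and suppose that $(y,k)$ and $(y,k+R)$ are fresh. Then its box is perfect, its packet enters in the uncorrelated state $\sigma^{\otimes m}$, and the packet is traced out afterwards. So the location acts on its data spins exactly as ${\cal N}_\cG$. If, moreover, its coin for \eqref{gate} succeeds, it acts as $\cG$, and we call it \emph{good}. Let $U$ be the set of locations which are not good.

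Condition on $F$ and on all coins, and sum over the labels $a$. By Theorem \ref{thm1}(i)--(iii) the result is a channel. At good locations the data undergo the operations of $\cQ'$ and are not coupled to other spins. At each location in $U$, expand the operation as a sum of tensor products of a map on its data spins and a map on the other spins. After the other spins are traced out, they contribute only scalar coefficients. So the channel has the stated form.

\medskip
\emph{Step 4: the law of $U$.} A location belongs to $U$ only if its own coin fails, or one of at most two packet coins fails, or one of at most $2R$ boxes is imperfect. A packet coin concerns at most two locations, and a box concerns at most $4R$ locations. An event of probability $q$ which concerns $j$ locations can be realized as the intersection of $j$ independent events of probability $q^{1/j}$, one assigned to each of these locations. We do this independently for all the events above. Then $U$ is contained in the set of locations for which at least one assigned event occurs. The locations belong to this set independently, with probability at most
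$$
p_1+2\sqrt{p_1}+2R(2\varepsilon)^{1/(4R)}\leq p .
$$
This proves the proposition. \qed

\noindent\textbf{Proof of Theorem \ref{thm3}.} Apply Proposition \ref{sim}, with $p=\min\{p_0,1/2\}$, to the circuit $\cQ'$ of Theorem \ref{ABthm}. Let $\Enc$ apply $\Enc'$ to the data spins and prepare the other spins in $\sigma$. Let $\Dec$ discard the other spins and apply $\Dec'$. Choose $C$ such that $L\geq m_0L'$.

With probability at least $1-\eta$ the set $U$ is harmless. By the remark after Theorem \ref{ABthm}, the decoded random channel is then a multiple of $\cQ$. Being trace preserving, it equals $\cQ$. This proves \eqref{comp}.

For B take $w=1$, let $\cQ$ be the identity circuit of depth $D=\lceil\exp(N^a)/\tau\rceil$, and let $\eta=\frac12\exp(-N^a)$. If $a<1/C$, then $L\leq N$ for large $N$. For $t=kT\leq\lambda^{-2}\exp(N^a)$ we have $k\leq D$, and we apply Proposition \ref{sim} to the first $k$ rounds of $\cQ'$. The control is the restriction of the one for the whole circuit. Let $\Dec_t$ discard all spins other than the data spins, apply the remaining rounds of $\cQ'$ without faults, and then apply $\Dec'$. The same argument bounds the error by $2\eta$. \qed

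\end{document}
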